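\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Mb}{\bar{M}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\chow}{CH}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\title[Finite Generation of the Integral Chow Ring of $\Mb_g$]{\boldmath Finite Generation of the Integral Chow Ring of $\Mb_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

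\begin{abstract}
We show that for $g \leq 5$ the integral Chow ring of the moduli stack $\Mb_g$ of stable curves is finitely generated, and is the same over every field containing $\bar{\qq}$. For every $g \geq 12$ it depends on the field, and over a suitable field it is not finitely generated.
\end{abstract}

\maketitle

\section{Introduction}

Mumford \cite{enum} and Faber \cite{faber} computed the rational Chow rings of $\Mb_2$ and $\Mb_3$. With integral coefficients the problem changes character, because automorphisms of curves produce torsion in arbitrarily high degree. Larson \cite{larson} solved it in genus $2$ (see also \cite{dlv}). His answer has three generators and four relations, and it does not depend on the base field, provided the characteristic is not $2$ or $3$. Before looking for such answers in higher genus, one would like to know when they exist.

\begin{quest} \label{q}
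For which $g$ is the integral Chow ring $\chow^*(\Mb_g)$ finitely generated and independent of the base field?
\end{quest}

The results beyond genus $2$ either invert primes or remove the boundary. Pernice \cite{pernice} computed $\chow^*(\Mb_3) \otimes \zz[1/6]$, and Bishop \cite{bishop} computed $\chow^*(M_3)$ over $\cc$. Canning and H.~Larson \cite{cl} proved that $\chow^*(\Mb_g) \otimes \qq$ is tautological, hence finite-dimensional, for $g \leq 7$. In the other direction, $\chow^*(\Mb_g) \otimes \qq$ is infinite-dimensional over $\cc$ whenever the cohomology of $\Mb_g$ is not of Tate type. This happens in large genus, for instance when $g \geq 67$ \cite[Remark~1.12]{clpw}.

We answer Question~\ref{q} for fields containing $\bar{\qq}$ in all but six genera.

\begin{thm} \label{thm:main}
Let $k$ be an algebraically closed field of characteristic zero.
\begin{enumerate}
\item If $2 \leq g \leq 5$, then $\chow^*(\Mb_{g,k})$ is a finitely generated ring, and
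\[\chow^*(\Mb_{g,k}) \to \chow^*(\Mb_{g,K})\]
is an isomorphism for every extension $K$ of $k$.
\item There is an extension $K$ of $k$ such that $\chow^{77}(\Mb_{g,K}) \otimes \zz/2\zz$ is infinite for every $g \geq 12$. For these $g$, the Chow ring depends on the extension of $k$.
\end{enumerate}
\end{thm}

For $g \leq 26$ the degree $77$ exceeds the dimension of $\Mb_g$, so the group in part~(2) is torsion. Dependence on the field also occurs over number fields, where the Chow ring detects Mordell--Weil groups of modular Jacobians.

\begin{thm} \label{thm:mw}
Let $p \geq 5$ be prime, and let $K$ be a field containing $\qq(\zeta_p)$. Then $\pic(Y_1(p)_K) \otimes \zz/p\zz$ is a subquotient of
\[\bigoplus_{i = 2p}^{3p-2} \chow^i(\Mb_{p+1,K}) \otimes \zz/p\zz.\]
In particular, if $K$ is a number field, this vector space has dimension at least $\rk J_1(p)(K) - p$. For $p \geq 11$, its dimension is unbounded as the number field $K$ varies.
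\end{thm}

We do not settle the genera $6 \leq g \leq 11$, and we do not give explicit presentations for $g \leq 5$. The field that we construct in Theorem~\ref{thm:main}(2) is not algebraically closed, so the theorem does not decide whether $\chow^*(\Mb_{12})$ is finitely generated over $\cc$.

With rational coefficients, one proves finiteness by stratifying $\Mb_g$ by dual graphs and covering each stratum by a product of spaces $M_{h,n}$. Integrally, one must keep the quotient by the automorphism group of the graph. This is a real difficulty, since Totaro \cite{tmotive} showed that even the Chow ring of the classifying stack of a group of order $64$ can fail to be finitely generated over a suitable field. Dual graphs of genus $4$ already have up to $384$ automorphisms.

We therefore use a coarser stratification, which records only the nodes that disconnect the curve, either alone or in pairs. For $g \leq 5$ its symmetry groups are small enough for Totaro's positive results to apply. Its building blocks are $3$-connected nodal curves. These have the same projective models as smooth curves, and in genus at most $5$ the models have codimension at most $3$. We can thus parameterize them by linear algebra, equivariantly in the marked points and nodes.

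For the negative results we use test families of curves with automorphisms, as Larson does with bielliptic curves in \cite{larson}. Attach $n$ tails to a curve in $M_{h,n}$. The resulting stratum forgets the order of the tails of equal genus. However, a hyperelliptic tail carries a $2$-torsion class none of whose powers vanishes, and placing a different power on each tail restores the order. In this way $\Mb_g$ detects the entire Chow ring of $M_{1,11}$ modulo $2$ as soon as $g \geq 12$.

\medskip

Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:wck} we reduce Theorem~\ref{thm:main}(1) to the weak Chow--K\"unneth property, and in Section~\ref{sec:elem} we prove this property for a class of finite quotients. Section~\ref{sec:strat} constructs the stratification. Section~\ref{sec:pres} gives presentations of its building blocks and finishes the proof of part~(1). Section~\ref{sec:test} proves part~(2) and Theorem~\ref{thm:mw}.

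\subsection{Assumptions on Characteristic}
All fields have characteristic zero, and $k$ is algebraically closed.

\subsection{Remark}
The use of K\"unneth properties to control Chow rings of moduli of curves is due to Canning and H.~Larson \cite{cl}, who work rationally. The arguments with the diagonal in Proposition~\ref{prop:fg} and Lemma~\ref{lm:m111} are of the type introduced by Bloch and Srinivas \cite{bs}. The construction of the field $K$ follows Totaro \cite{tmotive}. The graph decomposition in Section~\ref{sec:strat} is classical; compare the $3$-edge-connectivization in \cite{cv}.

\section{Notation \label{sec:notation}}

Our stacks are quotient stacks of finite type, and their Chow groups are the integral Chow groups of Edidin and Graham \cite{EdGr}. We abbreviate $A \otimes \zz/p\zz$ to $A/p$. An \emph{affine bundle} is a torsor under a vector bundle. We write $\pp V = \operatorname{Proj} \sym V$, so that $V$ is the space of linear forms.

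\begin{defi}[\cite{tmotive}]
A stack $X$ over $k$ has the \emph{weak Chow--K\"unneth property}, or \emph{is WCK}, if $\chow_*(X) \to \chow_*(X_K)$ is surjective for every extension $K$ of $k$.
\end{defi}

\begin{defi}
A connected nodal curve is \emph{$3$-connected} if it remains connected after normalizing any one or two nodes.
\end{defi}

\begin{defi}
Let $N_{h,a,b}$ be the stack of stable $b$-pointed $3$-connected curves of genus $h$, equipped with $a$ distinct marked nodes and an ordering of the two branches at each of them. The group
\[H_{a,b} = (S_2 \wr S_a) \times S_b\]
acts on it by relabeling.
\end{defi}

Normalizing the marked nodes identifies $N_{h,a,b}$ with an open substack of the stack of possibly disconnected stable curves with $2a + b$ marked points. In particular it is smooth.

\section{Reduction to the weak Chow--K\"unneth property \label{sec:wck}}

\begin{lm} \label{lm:perm} \
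\begin{enumerate}
\item An open substack of a WCK stack is WCK.
\item If a closed substack of $X$ and its complement are WCK, then so is $X$.
\item If $Y \to X$ is an affine bundle, then $Y$ is WCK if and only if $X$ is.
\item Suppose that $Y \to X$ is projective, and that every field-valued point of $X$ lifts to $Y$. If $Y$ is WCK, then so is $X$.
\end{enumerate}
\end{lm}
\begin{proof}
The localization sequence gives (1) and (2), and homotopy invariance gives (3). In (4), work on a finite-dimensional approximation of $X$. The generic point of each subvariety lifts, so pushforward is surjective over every extension of $k$.
\end{proof}

\begin{prop} \label{prop:fg}
If $\Mb_g$ is WCK, then $\chow^*(\Mb_g)$ is a finitely generated ring, and it maps isomorphically to $\chow^*(\Mb_{g,K})$ for every extension $K$ of $k$.
\end{prop}
\begin{proof}
Using frames of the tricanonical system, write $\Mb_g = [Y/\gl_r]$ with $Y$ smooth and quasiprojective. In any bounded range of degrees, the Chow groups of $\Mb_g$ are those of a smooth quasiprojective variety $U$ which is open in a vector bundle over $\Mb_g$. By Lemma~\ref{lm:perm}, the variety $U$ is WCK.

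The map $\chow^*(U) \to \chow^*(U_K)$ is injective, because a rational equivalence over $K$ can be spread out over a $k$-variety and specialized to a $k$-point. It is therefore an isomorphism.

Next, $\chow_*(W) \otimes \chow_*(U) \to \chow_*(W \times U)$ is surjective for every scheme $W$ of finite type. Indeed, we may take $W$ integral. By the WCK property for $k(W)$, any class on $W \times U$ differs from some $[W] \times \beta$ by a class supported over a proper closed subset of $W$, and we conclude by Noetherian induction.

Take $W$ to be a smooth compactification of $U$, and write the class of the diagonal in $W \times U$ as a finite sum $\sum \alpha_i \times \beta_i$. For $z \in \chow^*(W)$, this gives
\[z|_U = \sum_i \deg(z \cdot \alpha_i) \beta_i.\]
Thus the $\beta_i$ generate $\chow^*(U)$ as a group, and each $\chow^i(\Mb_g)$ is finitely generated.

Finally, $Y$ is the frame bundle of a rank $r$ vector bundle on $\Mb_g$. So $\chow^*(Y)$ is the quotient of $\chow^*(\Mb_g)$ by the Chern classes of this bundle. As this quotient vanishes above degree $\dim Y$, the ring $\chow^*(\Mb_g)$ is generated in degrees at most $\max(r, \dim Y)$.
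\end{proof}

\section{Quotients of elementary stacks \label{sec:elem}}

\begin{defi}
Let a finite group $H$ act on a stack $N$. We call $N$ \emph{$H$-elementary} if $[N/H]$ is obtained from $BH$ by finitely many steps of the following kinds:
\begin{enumerate}
\item[(E1)] Base change along $B(\gl_r^I \rtimes H) \to BH$, for a finite $H$-set $I$. In other words, we choose a rank $r$ vector bundle for each $i \in I$.
\item[(E2)] Passage to an affine bundle.
\item[(E3)] Passage to an open substack.
\end{enumerate}
We call $N$ \emph{piecewise $H$-elementary} if it has a finite filtration by $H$-invariant closed substacks with the following property. Each successive difference, with its reduced structure, is a disjoint union of open and closed pieces, which are permuted by $H$ and are elementary for their stabilizers.
\end{defi}

Choosing a subbundle or a quotient bundle of given rank in a vector bundle is a composite of these steps. The same is true if we make one such choice for each element of an $H$-set. It is also true of choosing an isomorphism between two line bundles.

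\begin{lm} \label{lm:prod} \
\begin{enumerate}
\item A piecewise $H$-elementary stack is piecewise $H'$-elementary for any homomorphism $H' \to H$.
\item Let $H$ act on a finite product $\prod_v N_v$, permuting the factors. If each $N_v$ is piecewise elementary for the stabilizer $H_v$ of $v$, then the product is piecewise $H$-elementary.
\end{enumerate}
\end{lm}
\begin{proof}
The three kinds of steps are preserved by base change, which proves (1).

For (2), filter the product by the sum of the indices in the filtrations of the factors. Replacing $H$ by the stabilizer of a product of pieces and using (1), we reduce to the case in which each $N_v$ is $H_v$-elementary. We treat one orbit of factors at a time, and perform each step in the construction of $N_v$ simultaneously on all factors in its orbit. A step (E1) with index set $I$ becomes one with index set $H \times_{H_v} I$. A product of affine bundles is an affine bundle, and a product of open immersions is an open immersion.
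\end{proof}

We will use the following theorem of Totaro. \emph{If $P$ is a $p$-group of order at most $p^4$, or a group of order $32$, then $BP$ is WCK over $k$.} See \cite[Theorems~11.1 and~17.4]{tbook} and \cite[Theorem~10.1]{tmotive}.

\begin{prop} \label{prop:elem}
Suppose that $|H|$ is divisible neither by $2^6$ nor by the fifth power of an odd prime. If $N$ is piecewise $H$-elementary, then $[N/H]$ is WCK.
\end{prop}
\begin{proof}
First, $BH'$ is WCK for every subgroup $H' \subseteq H$. Indeed, by push-pull, its Chow groups over any field are generated by pushforwards from the classifying stacks of its Sylow subgroups, and Totaro's theorem applies to those.

By Lemma~\ref{lm:perm}(2) we may assume that $N$ is $H$-elementary. The steps (E1) can be performed first. So by Lemma~\ref{lm:perm}(1) and~(3), it suffices to treat $BG$ for
\[G = \Big(\prod_{i \in I} \gl_{r_i}\Big) \rtimes H,\]
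where $H$ permutes the factors.

A field-valued point of $BG$ consists of an $H$-torsor, together with a module of ranks $(r_i)$ over the \'etale algebra obtained by twisting $I$. Such a module has a full flag. By Lemma~\ref{lm:perm}(4), we may therefore replace each $\gl_{r_i}$ by its upper triangular subgroup. Splittings of the flags form a tower of affine bundles, so we may further replace it by its diagonal torus.

Now $G = \mathbb{G}_m^J \rtimes H$ for an $H$-set $J$. In degrees at most $n$, the Chow groups of $BG$ are those of $[(\pp^n)^J / H]$. The standard cell decomposition of $\pp^n$ stratifies this stack by vector bundles over stacks $BH'$ with $H' \subseteq H$. Hence it is WCK.
\end{proof}

\section{\boldmath A stratification of $\Mb_g$ \label{sec:strat}}

Let $C$ be a stable curve of genus $g$. Call two vertices of its dual graph \emph{equivalent} if they cannot be separated by deleting at most two edges. By Menger's theorem, this means that they are joined by three edge-disjoint paths.

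Let $\Gamma$ be the graph whose vertices are the equivalence classes, and whose edges are the nodes joining inequivalent components. Every cut of the dual graph with at most two edges is a cut of $\Gamma$. So no two vertices of $\Gamma$ are joined by three edge-disjoint paths. Consequently $\Gamma$ is a \emph{cactus}, by which we mean a connected graph without loops in which every edge lies on at most one cycle.

Fix a vertex $v$ of $\Gamma$. We call the connected components of $\Gamma \smallsetminus v$ the \emph{limbs} at $v$. Each limb is attached to $v$ by two edges of a cycle, or by one separating edge. Let $a_v$ and $b_v$ be the numbers of limbs of these two kinds.

The subcurve of $C$ corresponding to a limb is connected. This is clear for a limb attached by one edge. If it failed for a limb attached by two edges, then each of these edges would separate $C$, and hence $\Gamma$, although they lie on a cycle.

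Replace each limb of the first kind by a node, and each limb of the second kind by a marked point. This gives a stable pointed curve $D_v$, whose genus we denote by $h_v$. Edge-disjoint paths in the dual graph of $C$ descend to edge-disjoint paths in that of $D_v$, so $D_v$ is $3$-connected. We call the cactus $\Gamma$, with its vertices labeled by the $h_v$, the \emph{type} of $C$.

\begin{prop} \label{prop:strat}
The curves whose type has at least $m$ edges form a closed subset of $\Mb_g$. The curves of a given type $\Gamma$ with $m$ edges are open and closed among those whose type has exactly $m$ edges. They form a smooth substack isomorphic to
\[\Big[\prod_v N_{h_v, a_v, b_v} \Big/ \aut \Gamma\Big].\]
\end{prop}
\begin{proof}
Glue arbitrary curves $D_v \in N_{h_v,a_v,b_v}$ according to $\Gamma$. Since $D_v$ stays connected when one node is normalized, induction on the size of a limb shows that each limb gives a connected subcurve. Edge-disjoint paths in the dual graph of $D_v$ therefore lift, so all components of $D_v$ are equivalent. Components lying over distinct vertices are separated by at most two edges of $\Gamma$. Thus gluing is inverse to the construction above. It gives an equivalence between the groupoid of geometric points of the displayed stack and that of curves of type $\Gamma$.

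Now deform a curve of type $\Gamma$. Smoothing nodes contracts edges of the dual graph, and equivalent vertices stay equivalent. If no edge of $\Gamma$ is contracted, then all cuts with at most two edges survive, and the type is unchanged. Otherwise the new type has fewer edges. This proves the first two assertions.

It also shows that the locus of type $\Gamma$ in a versal deformation is the smooth subspace on which the nodes belonging to $\Gamma$ persist. So the gluing map to this locus is \'etale. Being an equivalence on geometric points, it is an isomorphism.
\end{proof}

The stabilizer of $v$ in $\aut \Gamma$ permutes the limbs at $v$, so it acts on $N_{h_v,a_v,b_v}$ through $H_{a_v,b_v}$.

\begin{lm} \label{lm:bounds}
Every vertex satisfies $h_v + a_v + b_v \leq g$. If $g \leq 5$, then $|\aut \Gamma|$ is divisible neither by $2^6$ nor by the cube of an odd prime.
\end{lm}
\begin{proof}
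The genus $g$ is the sum of $h_v$ and the genera of the limbs at $v$. Each limb has positive genus by stability, which gives the first assertion.

Suppose that $g \leq 5$ and that $\Gamma$ has an edge. Let $c$ be the number of cycles of $\Gamma$, and let $l$ be the number of \emph{leaves}, meaning vertices with $a_v + b_v = 1$. Consider the incidence graph between the vertices of $\Gamma$ on one side, and its cycles and separating edges on the other. This is a tree, whose ends are the leaves of $\Gamma$. An automorphism of $\Gamma$ that fixes the leaves acts trivially on this tree, so it can only exchange the two edges in cycles of length $2$. Hence $|\aut \Gamma|$ divides $2^c \cdot l!$.

It remains to show $l + c \leq 6$, since the $2$-adic valuation of $l!$ is at most $l - 1$. Computing $\chi(\oo_C)$ gives
\[g = c + \sum_v (h_v - a_v).\]
By stability, every leaf contributes at least $1$ to the sum. A $3$-connected curve has no nodes in genus $0$, and at most one node in genus $1$. Since $h_v + a_v \leq 5$, the only possible negative term is $-1$, with $(h_v, a_v) = (2,3)$.

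At such a vertex, all three limbs have genus $1$. There cannot be two such vertices $v$ and $w$, because the limb at $w$ containing $v$ would contain two of the limbs at $v$. Therefore $l + c \leq g + 1 \leq 6$.
\end{proof}

\section{\boldmath Presentations of the stacks $N_{h,a,b}$ \label{sec:pres}}

The purpose of this section is to prove the following.

\begin{thm} \label{thm:pres}
If $h + a + b \leq 5$, then $N_{h,a,b}$ is piecewise $H_{a,b}$-elementary.
\end{thm}

In each case we list a sequence of choices that is compatible with relabeling. The last step is always to impose the open conditions that the curve be nodal and $3$-connected, and that the marked points be distinct smooth points. We will not repeat this step.

\subsection{Genus zero}

\begin{lm} \label{lm:conic}
For $0 \leq n \leq 5$, the stack of smooth genus $0$ curves with $n$ distinct marked points is $S_n$-elementary.
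\end{lm}
\begin{proof}
Choose a bundle $V$ of rank $3$, and $n$ distinct points of $\pp V$ with no three collinear. They impose independent conditions on conics. Choose a smooth conic $P$ through them, and an isomorphism $\oo_P(1) \simeq \omega_P^{-1}$. By the anticanonical embedding, these data are equivalent to the pointed curve.
\end{proof}

This handles $N_{0,0,b} = M_{0,b}$ for $b \leq 5$, and $N_{1,1,b} = M_{0,b+2}$ for $b \leq 3$.

\subsection{Genus one}

The stack $N_{1,0,b}$ parameterizes irreducible curves $D$ of genus $1$ with marked points $x_1, \ldots, x_b$. For $b = 1$, Weierstrass form presents it as an open substack of a vector bundle over $B\mathbb{G}_m$. The case $b = 2$ is treated in the next subsection.

For $b = 3$ or $4$, the space $V = H^0(\oo_D(x_1 + \cdots + x_b))$ embeds $D$ as a plane cubic, or as a complete intersection of two quadrics. The marked points are cut out by a distinguished section $s \in V$.

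So choose $V$ of rank $b$ and a nonzero $s \in V$. Then choose $b$ distinct points of the hyperplane $s = 0$, with no three collinear if $b = 4$. They impose independent conditions on cubics if $b = 3$, and on quadrics if $b = 4$. Finally choose a cubic, or a pencil of quadrics, through these points. The resulting curve has degree $b$, so $s$ cuts out exactly the chosen points. Thus these data are equivalent to the pointed curve.

\subsection{Double covers}

Let $P$ be a smooth curve of genus $0$, let $L$ be a line bundle of degree $h + 1$ on $P$, and let $f \in H^0(L^2)$. Then $y^2 = f$ defines a double cover of $P$ of genus $h$. Every curve in $N_{1,0,2}$ is canonically such a cover, via the pencil $|x_1 + x_2|$.

For $h \geq 2$, the stable hyperelliptic curves form a closed substack of $\Mb_h$, which is all of $\Mb_2$ when $h = 2$. Each carries a unique hyperelliptic involution, whose quotient is a tree of rational curves \cite{cornalba}. The preimage of a node of the quotient consists of at most two nodes, and these disconnect the curve. So for a $3$-connected curve, the quotient is smooth. The hyperelliptic locus in $N_{h,a,b}$ therefore consists exactly of the double covers described above.

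Filter this locus by the number of conjugate pairs among the marked points, and take as pieces the loci where these pairs are prescribed. On one piece, the markings lie over a fixed number of distinct points $p_i \in P$.

We first choose $P$, $L$, and the $p_i$. If $h$ is even, the pair $(P, L)$ is equivalent to the rank $2$ bundle $V = H^0(L \otimes \omega_P^{h/2})$, and we choose the $p_i$ in $P = \pp V$. If $h$ is odd, there are at most two points $p_i$, and we use Lemma~\ref{lm:conic}. In this case $L$ is equivalent to the line bundle $H^0(L \otimes \omega_P^{(h+1)/2})$ on the base.

Over each $p_i$ lies one of the following.
\begin{itemize}
\item A single marked point. We choose $y_i \in L|_{p_i}$, and require $f(p_i) = y_i^2$.
\item A conjugate pair $\pm y_i$. We do the same, with $y_i \neq 0$.
\item A marked node with ordered branches. We choose a nonzero $y_i \in (L \otimes \omega_P)|_{p_i}$, and require $f$ to vanish to order $2$ at $p_i$ with leading coefficient $y_i^2$.
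\end{itemize}
Exchanging two conjugate points, or two branches, changes the sign of $y_i$. So relabeling acts linearly on the $y_i$.

These requirements prescribe $f$ on a divisor of degree at most $3a + b$. Unless $(h,a,b) = (2,3,0)$, we have $3a + b \leq 2h + 3$. The conditions are then independent, and the choices of $f$ form an affine bundle.

In the excluded case, the curve is the union of two smooth rational curves meeting at three points. So $N_{2,3,0}$ is a finite disjoint union of copies of $\operatorname{Spec} k$, which is piecewise elementary.

\subsection{Canonical curves of genus three and four}

It remains to treat the open locus of non-hyperelliptic curves for $3 \leq h \leq 5$. We use the following theorem of Franciosi and Tenni \cite{ft}. \emph{If a $3$-connected nodal curve $D$ of genus at least $3$ is not a double cover of $\pp^1$, then its canonical ring is generated in degree $1$.}

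Thus the canonical ring is $R/I$, where $R = \sym V$ and $V = H^0(\omega_D)$. By Serre duality and Riemann--Roch, it is Gorenstein with Hilbert series
\[\frac{1 + (h-2)t + (h-2)t^2 + t^3}{(1-t)^2}.\]
For $h = 3$, it follows that $D$ is a plane quartic. For $h = 4$, it is a complete intersection of a quadric and a cubic, because Gorenstein ideals of codimension $2$ are complete intersections.

We will parameterize pairs consisting of $V$ and a marked curve $D \subset \pp V$. The additional choice of an isomorphism $\oo_D(1) \simeq \omega_D$ then gives the stack of abstract marked curves. In every case we begin by choosing $V$, the positions in $\pp V$ of the marked points and nodes, and at each marked node the ordered pair of distinct tangent lines to its branches.

Suppose $h = 3$, so that $a + b \leq 2$. Consider a marked node at $[1:0:0]$, with tangent lines $\ell, \ell' \in \langle y, z \rangle$. It imposes five linear conditions on the quartic. Namely, the coefficients of $x^4$, $x^3y$, and $x^3z$ vanish, and the coefficient of $x^2$ is a multiple of $\ell\ell'$. A marked point imposes one condition. These conditions are independent if $a \leq 1$.

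If there is a second node at $[0:1:0]$, the only monomial involved in both sets of conditions is $x^2y^2$. So the ten conditions are independent, unless the line $z = 0$ joining the nodes is a tangent line at both. In that case they have rank $9$. This closed locus has four pieces, according to which branch at each node is tangent to the joining line. On each piece we choose only the other tangent line at each node. Thus in all cases the allowed quartics form a projective bundle.

Suppose $h = 4$, so that $a + b \leq 1$. We choose a quadric $Q$, and then a cubic $F \in H^0(\oo_Q(3))$, both up to scaling. A marked point imposes one linear condition on each.

For a marked node $x$, let $\Pi$ be the plane spanned by the two tangent lines. There are two pieces. On the open piece, $Q$ is smooth at $x$ with tangent plane $\Pi$. The image of $F$ in $\oo_{Q,x}/\mathfrak{m}_x^3$ must then lie in the line spanned by the equation of the pair of tangent lines. This is five independent conditions. On the closed piece, $Q$ is singular at $x$ and contains the two lines, while $F$ vanishes on the first-order neighborhood of $x$ in $\Pi$. This is three independent conditions on $F$. On both pieces the linear conditions on $Q$ have constant rank, because $\gl_4$ acts transitively on ordered pairs of distinct incident lines.

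\subsection{Canonical curves of genus five}

Here $a = b = 0$. By the theorem of Buchsbaum and Eisenbud \cite{be}, the codimension $3$ Gorenstein ring $R/I$ has a minimal resolution
\[0 \to R(-6) \to F^\vee(-6) \xrightarrow{\Phi} F \to R.\]
Here $F$ has odd rank, $\Phi$ is alternating, and $I$ is minimally generated by the submaximal Pfaffians of $\Phi$. Conversely, this complex is exact whenever those Pfaffians generate an ideal of codimension $3$.

Since $I$ contains no linear forms, its syzygies have degree at least $3$. By the self-duality of the resolution, its generators have degree at most $3$. As $\dim I_2 = 3$, we get $F = R(-2)^3 \oplus R(-3)^m$ with $m$ even. By minimality,
\[\Phi = \begin{pmatrix} * & L \\ -L^t & 0 \end{pmatrix},\]
where $L$ is a $3 \times m$ matrix of linear forms. If $m > 2$, the three Pfaffians of degree $2$ vanish. So $m$ is $0$ or $2$.

The locus $m = 0$ is open. There $D$ is given by the choice of a rank $3$ subbundle of $\sym^2 V$.

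Suppose $m = 2$. Then $I_2$ is spanned by the $2 \times 2$ minors of $L$. Let $J$ be the ideal that they generate. The two cubic generators of $I$ are the entries of $qL$, for a row $q$ of three quadrics.

The minors have no common factor. Indeed, they are linearly independent, so a common factor would be linear. Then $D$ would contain the intersection of a hyperplane with two cubics, which is impossible for a curve of degree $8$. By the Hilbert--Burch theorem, $R/J$ is Cohen--Macaulay, with resolution
\[0 \to R(-3)^2 \xrightarrow{L} R(-2)^3 \to R.\]
Its canonical module is, up to a shift, the module $\Omega$ with the dual resolution
\[0 \to R(-3) \to R(-1)^3 \xrightarrow{L^t} R^2.\]
Let $W$ be the kernel of the surjection $(R/J)_3^{\oplus 2} \to \Omega_3$. It consists of the rows $qL$ modulo $J$, and its dimension does not depend on $L$.

We claim that the elements of $W$ with entries in $I/J$ form a line. Any $(w_1, w_2) \in W$ defines a homomorphism $\Omega(-3) \to R/J$, sending the two generators to $w_2$ and $-w_1$. For the cubic generators of $I$, the image is $I/J$. Both $\Omega(-3)$ and $I/J$ have Hilbert series $(2t^3 - 3t^4 + t^6)/(1-t)^5$, so $\Omega(-3) \simeq I/J$. The claim follows, because the canonical module has endomorphism ring $R/J$, whose degree zero part consists of the scalars.

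The locus $m = 2$ is therefore described by the following choices:
\begin{itemize}
\item bundles $V$, $A$, and $B$ of ranks $5$, $3$, and $2$, and an isomorphism $\det B \simeq \det A$;
\item a map $L \colon B \to A \otimes V$ whose minors have no common factor;
\item a line in $W$ which, together with $J$, generates an ideal of codimension $3$.
\end{itemize}
The isomorphism of determinants makes the minors into a map $A \to \sym^2 V$. These data give a flat family of curves, by exactness of the Pfaffian complex. In the other direction, take a family with $m = 2$ over a reduced base. We recover $A = I_2$ and $B = \ker(A \otimes V \to R_3)$, together with $L$ and the isomorphism of determinants. We recover the line in $W$ by the claim. The two constructions are inverse to each other. This completes the proof of Theorem~\ref{thm:pres}.

\subsection{Conclusion of proof in low genus}

Let $g \leq 5$, and let $\Gamma$ be the type of a curve of genus $g$. By Lemma~\ref{lm:bounds}, Theorem~\ref{thm:pres} applies at every vertex. By Lemma~\ref{lm:prod}, the product $\prod_v N_{h_v,a_v,b_v}$ is piecewise $(\aut \Gamma)$-elementary. Its quotient by $\aut \Gamma$ is then WCK, by Lemma~\ref{lm:bounds} and Proposition~\ref{prop:elem}.

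Proposition~\ref{prop:strat} and Lemma~\ref{lm:perm}(2) now show that $\Mb_g$ is WCK. Theorem~\ref{thm:main}(1) follows from Proposition~\ref{prop:fg}.

\section{Test families in higher genus \label{sec:test}}

Both negative results use the following setup. Let $Z \subset \Mb_g$ be a smooth locally closed substack, and let $U \subset \Mb_g$ be an open substack in which $Z$ is closed. Let $Z' \to Z$ be a torsor under a finite group $S$, and write $f \colon Z' \to U$ for the composite. The self-intersection formula gives
\begin{equation} \label{eq:self}
f^* f_* \alpha = e \cdot \sum_{\sigma \in S} \sigma^* \alpha,
\end{equation}
where $e$ is the top Chern class of the normal bundle of $Z$. Over every field, $\chow^*(U)$ is a quotient of $\chow^*(\Mb_g)$.

\subsection{Curves with hyperelliptic tails}

\begin{prop} \label{prop:tails}
Let $n \geq 3$ and $g \geq h + n$. Over any field $K$, the group $\chow^i(M_{h,n})/2$ is a subquotient of $\chow^{i + \binom{n+1}{2}}(\Mb_g)/2$.
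\end{prop}
\begin{proof}
Choose positive integers $g_1, \ldots, g_n$ with sum $g - h$. Let
\[Z' = M_{h,n} \times \prod_{j=1}^n M_{g_j,1},\]
and let $S \subseteq S_n$ be the group of permutations preserving the $g_j$. Then $Z = [Z'/S]$ is the locus of curves whose dual graph is the corresponding star. Write $\psi_j$ and $\psi'_j$ for the cotangent classes at the $j$th node, on the central curve and on the tail respectively. Then $e = \prod_j (-\psi_j - \psi'_j)$. For $z \in \chow^i(M_{h,n})$, define
\[\xi(z) = f_*\Big(z \cdot \prod_{j=1}^n (\psi'_j)^{j-1}\Big) \in \chow^{i + \binom{n+1}{2}}(U).\]

For each $j$, fix a curve $y^2 = x^{2g_j + 1} + 1$, marked at infinity. Its involution $y \mapsto -y$ acts by $-1$ on the cotangent line at the marked point. This gives a test family
\[M_{h,n} \times (B\mu_2)^n \to Z'.\]
The Chow ring of its base modulo $2$ is the polynomial ring $(\chow^*(M_{h,n})/2)[t_1, \ldots, t_n]$, where $t_j$ is the pullback of $\psi'_j$. By \eqref{eq:self}, the class $\xi(z)$ pulls back to
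\[\prod_j (t_j + \psi_j) \cdot \sum_{\sigma \in S} \sigma^* z \cdot \sigma^*\big(t_2 t_3^2 \cdots t_n^{n-1}\big).\]
Each $t_j + \psi_j$ is monic in $t_j$, so it is not a zero divisor. The monomials in the sum are distinct, and the coefficient of $t_2 t_3^2 \cdots t_n^{n-1}$ is $z$. Hence $\xi$ is injective modulo $2$.
\end{proof}

\subsection{\boldmath Zero-cycles on $M_{1,11}$}

The stack $M = M_{1,11}$ is a smooth variety of dimension $11$. Let $K$ be the union over $r$ of the function fields $k(M^r)$.

\begin{lm} \label{lm:m111}
The group $\chow^{11}(M_K)/2$ is infinite.
\end{lm}
\begin{proof}
The projections $M^r \to M$ define points $\eta_1, \eta_2, \ldots \in M(K)$. We show that their classes are linearly independent modulo $2$.

Suppose that a nonempty sum of distinct $\eta_i$ is divisible by $2$. We may assume that it involves $\eta_1$. The relation holds over some $k(M^r)$. Spreading it out, and specializing the last $r - 1$ coordinates to general $k$-points, we obtain
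\[\eta_1 + \alpha = 2\beta \in \chow_0(M_{k(M)}),\]
where $\alpha$ is defined over $k$.

Let $X$ be a projective resolution of the coarse space of $\Mb_{1,11}$ which is an isomorphism over $M$. By the localization sequence, there is a proper closed subset $Y \subset X$ and a relation
\[[\Delta_X] = 2 \Theta + \Theta_1 + \Theta_2 \in \chow^{11}(X \times X),\]
with $\Theta_1$ supported on $Y \times X$ and $\Theta_2$ supported on $X \times Y$. All of this is defined over a finitely generated field, so we may take $k = \cc$.

The cusp form of weight $12$ gives a nonzero class in $H^{11,0}(\Mb_{1,11})$; see \cite{fp}. Hence $H^{11,0}(X) \neq 0$. Let $H' \subsetneq H^{11}(X, \qq)$ be the largest sub-Hodge structure with no $(11,0)$ part. Let $\Lambda$ be the image of $H^{11}(X, \zz)$ in $H^{11}(X,\qq)/H'$. It is a nonzero lattice, on which $\chow^{11}(X \times X)$ acts.

The action of $\Theta_1$ on cohomology factors through pullback to a resolution of $Y$, and that of $\Theta_2$ factors through pushforward from one. So both kill $H^{11,0}(X)$. Their images therefore lie in $H'$, and they act as zero on $\Lambda$. Thus $\Lambda = 2\Lambda$, a contradiction.
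\end{proof}

Apply Proposition~\ref{prop:tails} with $(h, n, i) = (1, 11, 11)$. Together with Lemma~\ref{lm:m111}, it shows that $\chow^{77}(\Mb_{g,K})/2$ is infinite for every $g \geq 12$. By Proposition~\ref{prop:fg}, the stack $\Mb_g$ is then not WCK. This proves Theorem~\ref{thm:main}(2).

\subsection{Modular curves}

We now prove Theorem~\ref{thm:mw}, working over a field $K$ containing $\qq(\zeta_p)$.

Label the marked points of $M_{1,p}$ by $\ff_p$. Let $T \subset M_{1,p}$ be the closed subscheme of pointed curves $(E, (x_i))$ for which $i \mapsto x_i - x_0$ is a homomorphism. Then $T \simeq Y_1(p)$. A permutation of the labels that carries one point of $T$ into $T$ belongs to the affine group $G = \ff_p \rtimes \ff_p^\times$. The group $G$ preserves $T$, and its subgroup $\ff_p$ fixes $T$ pointwise. Attaching an elliptic tail at each marked point gives
\[Z' = [(T \times \Mb_{1,1}^p)/\ff_p] \to Z = [(T \times \Mb_{1,1}^p)/G] \subset \Mb_{p+1}.\]
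By Proposition~\ref{prop:strat}, applied to a star, $Z$ is smooth and locally closed. It has codimension $2p - 1$. The map $Z' \to Z$ is a torsor under $S = \ff_p^\times$.

Let $t \in \chow^1(Z')$ be the Chern class of a nontrivial character of $\ff_p$. We label the elements of $S$ so that $a^* t = at$. For $D \in \pic(T)$, define
\[\xi_j(D) = f_*(D \cdot t^j) \in \chow^{2p + j}(U) \qquad (0 \leq j \leq p - 2).\]

Our test family is the one in which all the tails are equal:
\[T \times \Mb_{1,1} \times B\ff_p \to Z'.\]
Recall that $\Mb_{1,1}$ is the weighted projective line with weights $4$ and $6$. Since $p \geq 5$, the Chow ring of the base modulo $p$ is $(\chow^*(T)/p)[\lambda, t]/(\lambda^2)$, where $\lambda$ is the Hodge class of the tails.

We compute the pullback of $e$ modulo $\pic(T)$. The normal bundle of $Z$ is built from the normal bundle of $T \subset M_{1,p}$ and the smoothings of the $p$ nodes. For the first, use the sequence
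\[0 \to H^0(T_E) \to \bigoplus_{i \in \ff_p} T_{x_i} E \to T M_{1,p} \to H^1(T_E) \to 0.\]
Translations act trivially on the outer terms, so the tangent space of $M_{1,p}$ is the regular representation of $\ff_p$. The normal space of $T$ therefore contains each nontrivial character once. The smoothings of the nodes form the regular representation, tensored with a line bundle whose class is $-\lambda$ modulo $\pic(T)$. Thus
\[e \equiv \prod_{a \in \ff_p^\times} (at) \cdot \prod_{a \in \ff_p} (at - \lambda) = -\lambda t^{2p-2}.\]
The product of two classes in $\pic(T)$ vanishes, since $T$ is a curve. So by \eqref{eq:self}, the class $\xi_j(D)$ pulls back to
\[-\lambda t^{2p - 2 + j} \cdot \sum_{a \in \ff_p^\times} a^j \, a^* D.\]

If every $\xi_j(D)$ vanishes modulo $p$, then $\sum_a a^j \, a^*D = 0$ in $\pic(T)/p$ for $0 \leq j \leq p-2$. Summing over $j$ gives $D = 0$ in $\pic(T)/p$. Hence $(\xi_0, \ldots, \xi_{p-2})$ is injective modulo $p$, which proves the first assertion of Theorem~\ref{thm:mw}.

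Finally, $X_1(p)$ has a rational point and $p - 1$ cusps. So $\pic(T)$ is the quotient of $\zz \oplus J_1(p)(K)$ by a subgroup with at most $p - 1$ generators, which gives the stated lower bound. For $p \geq 11$ the abelian variety $J_1(p)$ is nonzero, so it has infinite rank over $\bar{\qq}$ by \cite{fj}. The bound is therefore unbounded as $K$ varies over number fields.

\end{document}
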